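\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{notation*}{Notation}

\newcommand{\id}{{1_G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title{Minimal self-joinings for every countably infinite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

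\begin{abstract}
We show that every countably infinite group has a free measure preserving action that is mixing of all orders and has minimal self-joinings of all orders. For a non-amenable group, the action can be chosen so that every non-amenable subgroup also has only the obvious joinings. It follows that a countably infinite group has a free prime action exactly when it has no non-trivial finite normal subgroup.
\end{abstract}

\maketitle

\section{Introduction}
One way to measure the internal structure of a dynamical system is to ask how copies of it can be coupled. Let $G$ be a countably infinite group acting by measure preserving transformations on a standard probability space $(X,\mu)$. An \emph{$r$-fold self-joining} is a probability measure on $X^r$ that is invariant under the diagonal action and has all of its marginals equal to $\mu$. The product $\mu^{\otimes r}$ is always a self-joining, and there are always others in which some of the coordinates lie in a common orbit. We say that the action has \emph{minimal self-joinings of all orders} if, for every $r$, the product is the only $r$-fold self-joining under which the coordinates almost surely lie in distinct orbits. For free mixing actions of $\mathbb Z$ this is Rudolph's notion (see Lemma~\ref{lem:list}). We answer the question of which groups have such actions: all of them do.

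\begin{thm}\label{thm:main}
Every countably infinite group $G$ has a free action $(X,\mu,G)$ that is mixing of all orders and has minimal self-joinings of all orders.

Moreover, if $G$ is non-amenable, the action can be chosen so that for every non-amenable subgroup $H\leq G$ and every $r$, the product $\mu^{\otimes r}$ is the only $H$-invariant measure on $X^r$ with marginals $\mu$ under which the coordinates almost surely lie in distinct $G$-orbits.
\end{thm}

Most of the work is in the non-amenable case. There we use nothing about the group beyond Kesten's criterion, and so it need not be exact, be sofic, or contain an element of infinite order. The theorem has two direct consequences. Recall that an action is \emph{prime} if its only factors are itself and the one point system, and that its \emph{centralizer} is the group of automorphisms of $(X,\mu)$ commuting with it.

\begin{cor}\label{cor:prime}
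A countably infinite group has a free prime action if and only if it has no non-trivial finite normal subgroup. When it exists, the action can be taken to be mixing of all orders.
\end{cor}

\begin{cor}\label{cor:cent}
Let $G$ be a countable non-amenable group. A countable group $\Lambda$ is isomorphic to the centralizer of a free mixing action of $G$ if and only if the center of $G$ embeds in the center of $\Lambda$.
\end{cor}

\subsection{Earlier work}
Rudolph~\cite{rudolph} introduced minimal self-joinings, obtained the first example from Ornstein's random rank one construction~\cite{ornstein}, and used it to produce many counterexamples. Later examples include Chacon's transformation~\cite{dJRS} and the mixing rank one transformations, whose two-fold joinings were found by King~\cite{king}. Del Junco and Rudolph~\cite{dJR} developed the theory for actions of general groups, which raises the question of the groups for which examples exist.

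The answers we know of concern special classes of groups. The closest to Theorem~\ref{thm:main} is due to Danilenko~\cite{danilenko}, who constructed mixing rank one actions with minimal self-joinings for infinite direct sums of finite groups. More recently, Kra and Schmieding~\cite{KS} classified the self-joinings of certain extremely transitive actions on the Cantor set. The topological analog of our theorem is false: Bitar, Donoso, and Petite~\cite{BDP} bound the possible order of topological minimal self-joinings for every finitely generated abelian group.

The classical constructions use Rokhlin towers. For a general non-amenable group, the usual substitute is to take limits of factors of a Bernoulli shift, but this never produces minimal self-joinings (Proposition~\ref{prop:bernoulli}). We use an idea from the study of constraint satisfaction problems~\cite{BGMT,KMOW}: constraints that support pairwise independent, or more generally $k$-wise independent, distributions can be imposed consistently along an expanding hypergraph. The other borrowed tools are Thom's sets of small spectral radius~\cite{thom}, the counting method of Kleitman and Winston~\cite{KW}, and the cluster expansion of Koteck\'y and Preiss~\cite{KP}.

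\subsection{Plan of the paper and a conjecture}
Section~\ref{sec:def} contains the preliminaries. In Section~\ref{sec:construction}, we obtain the system as a limit of invariant measures on $\{-1,1\}^G$, each a small perturbation of the previous one. Sections~\ref{sec:stars}--\ref{sec:joinings} carry out the perturbation for non-amenable groups. We place translates of a large finite set at random, and force the configuration on each translate to be a word of a random code. A second copy of the system can be correlated with such a word only if it carries the same word in nearly the same place. Section~\ref{sec:amenable} gives the simpler perturbation needed for amenable groups, and the corollaries are proved in Section~\ref{sec:consequences}.

Our argument uses that the group is discrete, but we expect the conclusion to hold for some continuous groups.

\begin{conjecture}
For every $n\geq 2$, the group $\mathrm{SL}_n(\mathbb R)$ has a free mixing action with minimal self-joinings of all orders.
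\end{conjecture}

\section{Definitions and notation}\label{sec:def}
\subsection{Systems and joinings}
We write $\id$ for the identity of $G$, and \emph{free} always means free almost everywhere. An action is \emph{mixing of all orders} if $\mu(g_1A_1\cap\dots\cap g_kA_k)\to\prod_i\mu(A_i)$ for all measurable sets $A_i$ whenever $g_i^{-1}g_j\to\infty$ for all $i\neq j$.

\begin{lem}\label{lem:list}
Assume that $(X,\mu,G)$ is free, mixing, and has minimal self-joinings of all orders. Then every ergodic $r$-fold self-joining is the law of $(g_1x^{j(1)},\dots,g_rx^{j(r)})$, where $j$ is a fixed map, $x^1,\dots,x^k$ are independent with law $\mu$, and $(g_1,\dots,g_r)$ is independent of them and uniform on a finite orbit for simultaneous conjugation.
\end{lem}
\begin{proof}
The partition of the coordinates according to their orbits is almost surely constant. Choose one coordinate from each class and call these $x^1,\dots,x^k$. They are independent by hypothesis. By freeness, the $i$th coordinate is $g_ix^{j(i)}$ for a unique $g_i$, and the action conjugates the tuple $(g_i)$. The law of this tuple is an ergodic invariant measure on a countable set, and so is uniform on a finite orbit. Given the tuple, the law of $(x^1,\dots,x^k)$ is absolutely continuous with respect to $\mu^{\otimes k}$ and invariant under a subgroup of finite index. By mixing, it equals $\mu^{\otimes k}$.
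\end{proof}

The measures in the lemma are self-joinings of any action of $G$, and so the list cannot be shortened. If every finite conjugacy class is central, as for abelian groups and for groups with infinite conjugacy classes, they are the usual products of off diagonal joinings.

\subsection{Moments and cumulants}
From now on $X=\{-1,1\}^G$, with the action $(gx)_v=x_{g^{-1}v}$, and $\mu_0$ is the uniform product measure. For finite $T\subset G$, set $x_T=\prod_{v\in T}x_v$. The \emph{moments} of a probability measure $\mu$ are $m_\mu(T)=\int x_T\,d\mu$. Its \emph{cumulants} $\kappa_\mu(B)$, for finite nonempty $B$, are determined by
\[
m_\mu(T)=\sum_{\text{partitions }\CB\text{ of }T}\ \prod_{B\in\CB}\kappa_\mu(B).
\]
Equivalently, $\kappa_\mu(B)$ is the coefficient of $\zeta^B=\prod_{v\in B}\zeta_v$ in $\log\sum_Tm_\mu(T)\zeta^T$. On the coordinates in a finite set $U$, the density of $\mu$ with respect to $\mu_0$ is
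\begin{equation}\label{eq:density}
\sum_{T\subset U}m_\mu(T)x_T=\sum_{\CB}\prod_{B\in\CB}\kappa_\mu(B)x_B,
\end{equation}
where $\CB$ runs over the families of disjoint nonempty subsets of $U$. We set
\[
\|\mu-\mu'\|_\ell=\sup_{|T|\leq\ell}|m_\mu(T)-m_{\mu'}(T)|.
\]

Fix a left invariant metric on $G$ with integer values and finite balls. For finite $B\subset G$, let $L(B)$ be the least total edge length of a finite connected graph whose vertices lie in $G$ and include $B$. Then $L$ is monotone and left invariant, and $L(B\cup B')\leq L(B)+L(B')$ if $B$ meets $B'$. Walking around a spanning tree shows that if $B$ contains $k\geq2$ points at mutual distance at least $R$, then $L(B)\geq kR/2$.

\begin{definition}
An invariant probability measure $\mu$ on $X$ is \emph{clustering} if
\[
\sum_{B\ni\id}|\kappa_\mu(B)|z^{|B|}e^{tL(B)}<\infty\quad\text{for some }z,t>0.
\]
It is \emph{finitely dependent} if there is a finite symmetric set $K\ni\id$ such that $x|_U$ and $x|_{U'}$ are independent whenever $UK\cap U'=\emptyset$.
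\end{definition}

\begin{lem}\label{lem:cov}
Let $\mu$ be clustering and $k\in\mathbb N$. There is $\psi\in\ell^1(G)$ such that
\[
|\Cov_\mu(x_T,x_{T'})|\leq\sum_{v\in T,\ v'\in T'}\psi(v^{-1}v')\quad\text{whenever }|T|,|T'|\leq k.
\]
In particular, $\mu$ is mixing of all orders.
\end{lem}
\begin{proof}
If $T$ and $T'$ are disjoint, the covariance is the sum of $\prod\kappa_\mu(B)$ over the partitions of $T\cup T'$ in which some part meets both sets. Cumulants of order at most $2k$ are bounded. So we can take for $\psi(g)$ a large multiple of $\sum|\kappa_\mu(B)|$, summed over $B\supset\{\id,g\}$ with $|B|\leq2k$. Adding $1$ to $\psi(\id)$ covers the case that $T$ meets $T'$. Mixing of all orders follows by induction for monomials, and their span is dense.
\end{proof}

\subsection{Cluster expansions}
Let $\CP$ be a countable set of \emph{pieces}, each piece $P$ having a finite nonempty support $\supp P\subset G$. The support of a set or multiset of pieces is the union of their supports. It is \emph{connected} if it cannot be split into two nonempty parts with disjoint supports. A function $w$ on the finite subsets of $\CP$ is \emph{multiplicative} if $w(\emptyset)=1$ and $w(\gamma\cup\gamma')=w(\gamma)w(\gamma')$ whenever $\gamma$ and $\gamma'$ have disjoint supports. For finite nonempty multisets $n$ of pieces, define $w^c(n)$ by the formal identity
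\begin{equation}\label{eq:log}
\sum_\gamma w(\gamma)\zeta^\gamma=\exp\sum_nw^c(n)\zeta^n
\end{equation}
in variables $\zeta_P$, where $\zeta^n=\prod_{P\in n}\zeta_P$ with multiplicity.

\begin{lem}\label{lem:KP}
Let $w$ be multiplicative, with $|w(\gamma)|\leq\prod_{P\in\gamma}a(P)$ for some $a\geq0$. Assume that $b\colon\CP\to(0,\infty)$ and $\theta>0$ satisfy
\[
\sum_{P\colon v\in\supp P}a(P)b(P)e^{2\theta|\supp P|}\leq\theta\quad\text{for all }v\in G.
\]
Then $w^c(n)=0$ unless $n$ is connected, and
\[
\sum_{n\colon v\in\supp n}|w^c(n)|\,b^n\leq\theta\quad\text{for all }v\in G.
\]
Moreover,~\eqref{eq:log} holds numerically if $|\zeta_P|\leq b(P)$ and only finitely many $\zeta_P$ are nonzero.
\end{lem}
\begin{proof}
We may assume that $\CP$ is finite. Set $\bar a(P)=a(P)b(P)e^{\theta|\supp P|}$. Let $s_j$ be the supremum over $v$ of $\sum\bar a^\gamma$, summed over the connected sets $\gamma$ with $v\in\supp\gamma$ and $|\gamma|\leq j$. Removing a piece $P$ from a connected set leaves connected sets with disjoint supports, each meeting $\supp P$. So by induction,
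\[
s_{j+1}\leq\sup_v\sum_{P\colon v\in\supp P}\bar a(P)(1+s_j)^{|\supp P|}\leq\theta.
\]
Thus $\sum|w(\gamma)|b^\gamma e^{\theta|\supp\gamma|}\leq\theta$, the sum being over the connected sets with $v\in\supp\gamma$.

The left side of~\eqref{eq:log} is the partition function of the polymer model whose polymers are the connected sets, two being compatible if their supports are disjoint. We have verified the Koteck\'y--Preiss condition with the function $\theta|\supp\gamma|$. Under this condition (see~\cite{KP} and~\cite[Theorem 5.4]{FV}), the logarithm of the partition function is an absolutely convergent sum over connected tuples of polymers, and the terms involving a given polymer $\gamma$ have total absolute value at most $|w(\gamma)|b^\gamma e^{\theta|\supp\gamma|}$. Summing over the polymers whose support contains $v$ completes the proof.
\end{proof}

\section{Construction of the system}\label{sec:construction}
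\subsection{A finite version of minimal self-joinings}
Informally, we want to say that a correlation between $x$ and independent copies $y^1,\dots,y^r$ can only come from $x$ agreeing with a translate of some $y^i$ on a large window.

\begin{notation*}
Fix $r\geq1$ and a finite set $W\subset G$ containing $\id$. Write $x[g]=(x_{gw})_{w\in W}$ and $\by=(y^1,\dots,y^r)\in X^r$. A \emph{test} is a tuple $(T_0,\dots,T_r,D)$ of subsets of $W$. Given a test and an invariant measure $\mu$, set $f(a)=a_{T_0}-m_\mu(T_0)$ for $a\in\{-1,1\}^W$, and for $s\in G$ set
\begin{gather*}
\xi_s(\by)=\prod_{i=1}^ry^i_{sT_i},\qquad \varphi_s(x,\by)=f(x[s])\,\xi_s(\by),\\
\chi_s(x,\by)=\one\{y^i[sk]=x[s]\text{ for some }i\text{ and some }k\in D\},\\
\sigma=\max_{1\leq i\leq r}\ \sup_{k\in G\setminus D}|\Cov_\mu(x_{kT_0},x_{T_i})|.
\end{gather*}
We omit the subscript when $s=\id$. Note that $|\varphi_s|\leq2$ and $\sigma\leq1$.
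\end{notation*}

\begin{definition}
Let $H\leq G$. A $G$-invariant probability measure $\mu$ is \emph{$(H,r,W,\varepsilon)$-good} if for every test and every $H$-invariant coupling $\lambda$ of $\mu$ with $\mu^{\otimes r}$,
\[
\Bigl|\int\varphi\,d\lambda\Bigr|<\varepsilon+\sigma+2\int\chi\,d\lambda.
\]
\end{definition}

This is a weak* open condition on $\mu$. Indeed, there are finitely many tests, any sequence of couplings has a convergent subsequence, $\varphi$ and $\chi$ are continuous, and $\sigma$ is lower semicontinuous in $\mu$.

\begin{prop}\label{prop:step}
Assume one of the following:
\begin{enumerate}
\item $H\leq G$ is non-amenable and $\CC$ is the class of clustering measures;
\item $H=G$ is amenable and $\CC$ is the class of finitely dependent measures.
\end{enumerate}
Then for all $\mu\in\CC$, all $r$, $W$, $\ell$, and all $\varepsilon>0$, there is an $(H,r,W,8\varepsilon)$-good measure $\mu'\in\CC$ with $\|\mu'-\mu\|_\ell\leq\varepsilon$.
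\end{prop}

In proving this, we may assume that $\ell\geq2|W|$. Passing from $\mu$ to $\mu'$ then changes $f$ by at most $\varepsilon$ and $\sigma$ by at most $3\varepsilon$. So in Sections~\ref{sec:stars}--\ref{sec:amenable} we define $f$, $\varphi$, and $\sigma$ using $\mu$, and in place of goodness we prove that
\begin{equation}\label{eq:goal}
\Bigl|\int\varphi\,d\lambda\Bigr|\leq3\varepsilon+\sigma+2\int\chi\,d\lambda
\end{equation}
for every test and every $H$-invariant coupling $\lambda$ of $\mu'$ with $(\mu')^{\otimes r}$.

\subsection{Passing to the limit}
\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:step}]
If $G$ is amenable, let $\mathcal H=\{G\}$. Otherwise, let $\mathcal H$ be the countable family of finitely generated non-amenable subgroups, and note that every non-amenable subgroup contains one of them. Let $(H_n,r_n)$ list each element of $\mathcal H\times\mathbb N$ infinitely often, and let $W_n$ increase to $G$.

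Start with $\mu_0$, $\ell_0=2$, and $\varepsilon_0=1/2$. By Proposition~\ref{prop:step}, we can inductively choose an $(H_n,r_n,W_n,1/n)$-good measure $\mu_n\in\CC$ with $\|\mu_n-\mu_{n-1}\|_{\ell_{n-1}}\leq\varepsilon_{n-1}/2$. By openness, we then choose $\ell_n>\ell_{n-1}$ and $0<\varepsilon_n\leq\varepsilon_{n-1}/2$ such that every invariant measure within $\varepsilon_n$ of $\mu_n$ for $\|\cdot\|_{\ell_n}$ is good for the same parameters. The sequence converges to a measure $\mu$ with $\|\mu-\mu_n\|_{\ell_n}\leq\varepsilon_n$, and so $\mu$ is $(H_n,r_n,W_n,1/n)$-good for all $n$. Each $\mu_n$ is mixing of all orders and the moments of each order converge uniformly. Thus $\mu$ is mixing of all orders.

To see that the action is free, let $g\neq\id$ and let $X_g$ be its set of fixed points. Note that $|m_\mu(T)|\leq1/2$ when $|T|\in\{1,2\}$. If $g$ has finitely many conjugates, then $X_g$ is invariant under an infinite subgroup and so has measure $0$ or $1$. The bound on $m_\mu(\{\id,g\})$ excludes $1$. Otherwise, choose $v_n$ with the elements $v_n^{-1}gv_n$ distinct. The functions $x_{v_n}x_{gv_n}$ equal $1$ on $X_g$, and by multiple mixing they converge weakly to $m_\mu(\{\id\})^2\leq1/4$. Again $\mu(X_g)=0$.

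Finally, let $H\in\mathcal H$ and let $\lambda$ be an $H$-invariant measure on $X^{r+1}$ with marginals $\mu$, under which the coordinates lie in distinct $G$-orbits. By induction on $r$, it is a coupling of $\mu$ with $\mu^{\otimes r}$. Fix finite sets $T_0,\dots,T_r,D$, and let $n\to\infty$ with $(H_n,r_n)=(H,r)$. The corresponding events $\{\chi=1\}$ decrease to the event that $y^i=kx$ for some $i$ and some $k\in D$, which is null. Hence $|\int\varphi\,d\lambda|\leq\sigma$. By mixing, $\sigma\to0$ as $D$ increases to $G$. Thus $\int\varphi\,d\lambda=0$ for all $T_0,\dots,T_r$, meaning that $\lambda$ is the product measure.
\end{proof}

\section{Stars and their centers}\label{sec:stars}
In this section and the next two, we prove the non-amenable case of Proposition~\ref{prop:step}. We first choose a finite set $S\subset H$, whose left translates we call \emph{stars}. We then choose an invariant random family of stars that covers a typical point many times, although every finite subfamily has a member that barely meets the others.

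\subsection{Choice of the parameters}
Write $\kappa=\kappa_\mu$. Let $\nu$ be the law of $x[\id]$ under $\mu$ and let $\Sigma\subset\{-1,1\}^W$ be its support. Set $q=|\Sigma|$ and $\beta=\max_{a\in\Sigma}\nu(a)^{-1/2}$. Choose $t,z\in(0,1)$ such that
\begin{equation}\label{eq:z}
\sum_{B\ni\id}|\kappa(B)|z^{|B|}e^{2tL(B)+2|B|}\leq\frac13,
\end{equation}
and set $z_0=z/30$. Choose $A$, then $\tau\in(0,1)$, and then $R>0$ such that
\begin{gather}
e^A=e^2q\beta^2(e/z_0)^{2|W|},\label{eq:A}\\
(eq\beta/\tau)^\tau\leq e^{\varepsilon^2/80},\label{eq:tau}\\
\beta^2z^{-|W|}e^{tL(W)-tR\tau/4}\leq e^{-2A}.\label{eq:R}
\end{gather}
Set $\delta=\tau/16$. Let $K$ be the closed ball of radius $2R+2\diam W$ about $\id$, and say that $v$ and $v'$ are \emph{close} if $v^{-1}v'\in K$.

The last parameter is $N=|S|$. All estimates are for sufficiently large $N$, and $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$ with the other parameters fixed.

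\subsection{The shape of a star}
Given $S$, let $Q$ be the set of $h\in G$ for which there are more than $N^{1-\eta}$ pairs $(s,s')\in S^2$ with $s$ close to $hs'$, where $\eta$ is as in the next lemma. The set $Q$ is symmetric, and $\id\in Q\subset SKS^{-1}$.

\begin{lem}\label{lem:star}
There is $\eta\in(0,1/10)$ such that for arbitrarily large $N$, some $S\subset H$ with $|S|=N$ satisfies the following:
\begin{enumerate}
\item no two distinct points of $S$ are close;
\item $|Q|\leq N^{2\eta}$;
\item\label{it:norm} $\sum_{g\in G}|gS\cap U|^2\leq N^{2-2\eta}|U|$ for every finite $U\subset G$.
\end{enumerate}
\end{lem}
\begin{proof}
The first step follows Thom~\cite{thom}. By Kesten's theorem~\cite{kesten}, there is a finite symmetric $S_*\subset H$ whose uniform measure $\pi$ has norm $\rho<1$ as a convolution operator on $\ell^2(G)$. Choose $\eta\in(0,1/10)$ with $\rho<|S_*|^{-4\eta}$. The positive values of $\pi^{*n}$ lie in $[|S_*|^{-n},1]$, and so some dyadic level set $S_0$ has mass at least $1/(Cn)$, where $C$ depends only on $S_*$. With $N_0=|S_0|\leq|S_*|^n$, we have $\one_{S_0}\leq2CnN_0\pi^{*n}$. Thus the operator $u\mapsto\sum_{s\in S_0}u(\cdot\,s)$ has norm at most $2Cn\rho^nN_0\leq N_0^{1-4\eta}$ for large $n$. This norm is at least $1$, and so $N_0\to\infty$.

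Keep each point of $S_0$ independently with probability $a=N_0^{-2\eta}$. For $h\in G$ and $k\in K$, the pairs $s\neq s'$ in $S_0$ with $hs'=sk$ can be split into three families of at most $N_0$ disjoint pairs. Only $|K|N_0^2$ choices of $(h,k)$ can give any pairs. By Chernoff's bound, with probability tending to $1$ we keep $(1+o(1))aN_0$ points and, for every $(h,k)$, at most $6a^2N_0$ pairs. Fix such an outcome, delete one point from each surviving pair with $h=\id$, and call the remaining set $S$. Then the first statement holds and $N=(1+o(1))aN_0$.

For each $h$, at most $6|K|a^2N_0\leq N^{1-\eta}/2$ pairs $s\neq s'$ in $S$ have $s$ close to $hs'$. The number of such pairs with $s=s'$, summed over all $h$, is $N|K|$. Hence $|Q|\leq2|K|N^\eta\leq N^{2\eta}$. Finally, the operator associated to $S$ has norm at most $N_0^{1-4\eta}\leq N^{1-\eta}$, and applying it to $\one_U$ gives~\eqref{it:norm}.
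\end{proof}

\subsection{Sparse and dense sets}
A set $\Pi\subset G$ is \emph{sparse} if every finite nonempty $J\subset\Pi$ contains some $g$ such that fewer than $\delta N$ points of $gS$ are close to $(J\setminus\{g\})S$. A finite nonempty set $Y$ is \emph{dense} if for every $g\in Y$, at least $\delta N$ points of $gS$ are close to $(Y\setminus gQ)S$.

Set $\Gamma=(SKS^{-1})^2$, so that $Q^2\subset\Gamma$ and $|\Gamma|\leq N^5$. We call a subset of $G$ \emph{connected} if it is connected in the graph joining $g$ to the points of $g\Gamma$. Finite unions of dense sets are dense, and so are the components of a dense set. Set
\[
p=(\log N)/N.
\]

\begin{lem}\label{lem:dense}
We have $\sum_Y(100p)^{|Y|}\leq N^{-20}$, where the sum is over the connected dense sets containing $\id$.
\end{lem}
\begin{proof}
Let $Y$ be such a set and let $k=|Y|$. For $g\in Y$, assign each point of $gS$ that is close to $(Y\setminus gQ)S$ to one $g'\in Y\setminus gQ$ whose star it is close to. Each $g'$ receives at most $N^{1-\eta}$ points, and so $k\geq\delta N^\eta$.

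Choose each point of $Y$ independently with probability $a=N^{-\eta/3}$. Say that $g$ \emph{fails} if fewer than $a\delta N/2$ points of $gS$ are assigned to chosen points. By Chebyshev's inequality, this has probability at most $4N^{1-\eta}/(a\delta N)\leq a$. Let $Y_0$ consist of $\id$, the chosen points, and the failures. For some outcome, $|Y_0|\leq2ak+1\leq3ak$. Then $Y\setminus Y_0$ is contained in
\[
Y_0^+=\{g\in G\colon|gS\cap Y_0SK|\geq a\delta N/2\},
\]
and Lemma~\ref{lem:star}\eqref{it:norm} gives $|Y_0^+|\leq12|K|\delta^{-2}N^{1-5\eta/3}k\leq N^{1-\eta}k$.

As $Y\subset Y_0\Gamma$, the set $Y_0$ is connected in the graph defined by $\Gamma^3$. That graph has at most $N^{30j}$ connected sets of size $j$ containing $\id$. Since $a\log N\to0$, there are at most $2N^{90ak}\leq2^k$ choices for $Y_0$. Given $Y_0$, there are at most $(eN^{1-\eta})^k$ choices for $Y\setminus Y_0$. So the sum is at most $\sum_{k\geq\delta N^\eta}(200eN^{-\eta}\log N)^k\leq N^{-20}$.
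\end{proof}

Let $\Omega\subset G$ contain each point independently with probability $p$, and define
\begin{equation}\label{eq:Pi}
\Pi=\{g\colon\Omega\cap gQ^2=\{g\}\text{ and $g$ lies in no dense subset of }\Omega\}.
\end{equation}

\begin{lem}\label{lem:Pi}
The law of the set~\eqref{eq:Pi} is invariant, and:
\begin{enumerate}
\item $\Pi$ is sparse and $|\Pi\cap Q|\leq1$;
\item\label{it:add} $(\Pi\setminus Q)\cup\{\id\}$ is sparse with probability at least $1-N^{-19}$;
\item\label{it:cover} $\EE\bigl|\,|\Pi\cap S^{-1}|/(pN)-1\bigr|=o(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
A set in which $g'\notin gQ$ for all distinct $g,g'$ is sparse if it has no dense subset. Two points $h,h'$ of $Q$ satisfy $h'\in hQ^2$. This gives the first statement. If the set in~\eqref{it:add} is not sparse, there is a connected dense set $Y\ni\id$ with $Y\setminus\{\id\}\subset\Omega$, and this has probability at most $N^{-20}/p$. For~\eqref{it:cover}, note that $|\Omega\cap S^{-1}|$ is binomial with mean $pN\to\infty$, while $\PP(g\in\Omega\setminus\Pi)\leq p^2|Q|^2+N^{-20}=o(p)$.
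\end{proof}

\section{Riesz products}\label{sec:riesz}
We now impose a constraint on each star centered in a sparse set. Fix a real orthonormal basis $u_0=1,u_1,\dots,u_{q-1}$ of $L^2(\nu)$, and note that $|u_j|\leq\beta$. Extend $u_0$ to $\{-1,1\}^W$ by $1$ and the other functions by $0$. For $\alpha\in\{0,\dots,q-1\}^S$, set $u_\alpha(c)=\prod_su_{\alpha_s}(c(s))$, and let $|\alpha|$ be the number of nonzero entries of $\alpha$. We call $F\colon\Sigma^S\to[0,\infty)$ \emph{balanced} if
\[
F=1+\sum_{|\alpha|>\tau N}\hat F(\alpha)u_\alpha.
\]
Such an $F$ is a probability density for $\nu^S$, and so $F\leq\beta^{2N}$ and $|\hat F(\alpha)|\leq\beta^N$. Extend $F$ by zero and write $F_g(x)=F((x[gs])_{s\in S})$. The following proposition gives a meaning to the normalized product $\prod_{g\in\Pi}F_g\cdot\mu$.

\begin{prop}\label{prop:riesz}
Let $F$ be balanced. There are probability measures $\mu_\Pi$ on $X$, depending measurably and equivariantly on the sparse set $\Pi$, with the following properties.
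\begin{enumerate}
\item\label{it:insert} If $h\in\Pi$, then $\mu_\Pi\leq2F_h\cdot\mu_{\Pi\setminus\{h\}}$.
\item\label{it:compare} Assume that $|U|\leq\delta N$, or that $U=VSW$, where $V\subset G\setminus\Pi$ has at most two points and $\Pi\cup\{v\}$ is sparse for each $v\in V$. If $\Psi$ depends only on the coordinates in $U$, then
\[
\Bigl|\int\Psi\,d\mu_\Pi-\int\Psi\,d\mu\Bigr|\leq(e\beta)^{-2N}\|\Psi\|_\infty.
\]
\item\label{it:average} If $\Pi$ is the random set~\eqref{eq:Pi}, then $\mu'=\EE\mu_\Pi$ is clustering.
\end{enumerate}
\end{prop}

The proof takes up the rest of this section. The point is that a nonconstant term of $F_g$ is a product of many mean zero factors, which by sparseness are mostly far from all other factors. To contribute to an integral they must be joined by long cumulants of $\mu$, and this costs more than the size of $F$.

\subsection{Expanding the product}
We use three kinds of pieces, each carrying a function on $X$:
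\begin{itemize}
\item a \emph{star term} is a pair $(g,\alpha)$ with $|\alpha|>\tau N$; it has \emph{center} $g$, support $gSW$, and function $\hat F(\alpha)u_\alpha((x[gs])_s)$;
\item a \emph{source} is a point $v\in G$; it has support $\{v\}$ and function $x_v$;
\item a \emph{block} is a finite nonempty set $B$; it has support $B$ and function $\kappa(B)x_B$.
\end{itemize}
For a finite set $\gamma$ of pieces, let $J(\gamma)$ be its set of centers and $U(\gamma)$ its set of sources. A \emph{window} of $\gamma$ is a pair $(g,s)$ with $\alpha_s\neq0$ for some $(g,\alpha)\in\gamma$, and we regard it as a labeled copy of the set $gsW$. A window is \emph{lonely} if it meets no other window and no source of $\gamma$, and contains every block of $\gamma$ that meets it.

Say that $\gamma$ is \emph{admissible} if its star terms have distinct centers, its blocks are disjoint, it has no lonely window, and the centers in each of its connected components form a sparse set. For admissible $\gamma$, let $w(\gamma)$ be the $\mu_0$-integral of the product of the functions of its pieces. Otherwise set $w(\gamma)=0$. Then $w$ is multiplicative and translation invariant. If $w(\gamma)\neq0$, every block is covered by windows and sources, since an uncovered coordinate integrates to zero.

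\begin{lem}\label{lem:expand}
Let $\Pi$ be finite and sparse, and let $U$ and $U^+\supset U\cup\Pi SW$ be finite. Then
\[
Z_\Pi(\zeta):=\int\prod_{g\in\Pi}F_g\prod_{v\in U}(1+\zeta_vx_v)\,d\mu=\sum_\gamma w(\gamma)\zeta^{U(\gamma)},
\]
where $\gamma$ runs over the sets with centers in $\Pi$, sources in $U$, and blocks in $U^+$.
\end{lem}
\begin{proof}
Expand the products, and insert the density~\eqref{eq:density} on $U^+$. This gives the stated sum together with the terms having a lonely window. Group these extra terms according to their star terms, their sources, their set of lonely windows, and their blocks outside the lonely windows. Within a group, the disjoint blocks inside a lonely window $(g,s)$ are arbitrary. By~\eqref{eq:density}, summing over them gives the density of $\mu$ on $gsW$. The only other factor involving these coordinates is $u_{\alpha_s}(x[gs])$. So the sum over the group has the factor $\int u_{\alpha_s}\,d\nu=0$.
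\end{proof}

For finite $J,U\subset G$, let $\ex(J,U)$ be the least number of pairs $(g,s)\in J\times S$ that must be marked so that the points $gs$ of the unmarked pairs are at distance greater than $R$ from each other and from $U$.

\begin{lem}\label{lem:marks}
If $J$ is sparse, then $\ex(J,U)\leq\delta N|J|+|U|$. If $\Pi$ and $U$ are as in Proposition~\ref{prop:riesz}\eqref{it:compare} and $J\subset\Pi$, then $\ex(J,U)\leq4\delta N|J|$.
\end{lem}
\begin{proof}
We may assume that $J\neq\emptyset$. Order $J$ so that each star has fewer than $\delta N$ points close to earlier stars, and mark these points. No two unmarked points are close. So each point of $U$ is within $R$ of at most one unmarked point, which we also mark. This proves the first bound, and the second when $|U|\leq\delta N$.

If $U=VSW$, order and mark $J\cup\{v\}$ in the same way for $v\in V$. If $vs$ is unmarked, then no unmarked point coming from $J$ is within $R$ of $vsW$. If $vs$ is marked, there is at most one such point, and we mark it. This marks at most $\delta N(|J|+1)$ pairs of $J\times S$. Taking the union over $v\in V$ gives the bound.
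\end{proof}

\begin{lem}\label{lem:cost}
If $w(\gamma)\neq0$, $J=J(\gamma)$, and $U=U(\gamma)$, then the blocks of $\gamma$ satisfy
\[
\sum_BL(B)\geq\frac R2\bigl(\tau N|J|-2\ex(J,U)\bigr)-N|J|L(W).
\]
\end{lem}
\begin{proof}
Fix an optimal marking. Join two windows, sources, or blocks of $\gamma$ when they intersect, and call the resulting components \emph{groups}. Discard the groups with exactly one unmarked window and at least one marked window. The remaining groups contain at least $\tau N|J|-2\ex(J,U)$ unmarked windows.

Let $E$ be the union of a remaining group with $k\geq1$ unmarked windows. If $k\geq2$, then $L(E)\geq kR/2$. If $k=1$, the group has just one window. This window is not lonely and the blocks are covered by windows and sources, so the group contains a source and $L(E)\geq R$. On the other hand, $L(E)$ is at most the sum of $L(B)$ over the blocks of the group plus $L(W)$ for each of its windows. Summing over the groups gives the statement.
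\end{proof}

\subsection{The measures $\mu_\Pi$}
Set $a(B)=|\kappa(B)|z^{|B|}e^{tL(B)}$ for a block $B$. Let $w(\gamma)\neq0$, $J=J(\gamma)$, and $U=U(\gamma)$. Then $|w(\gamma)|\leq\beta^{2N|J|}\prod_B|\kappa(B)|$ and $\sum_B|B|\leq N|W||J|+|U|$. Assume that $\ex(J,U)\leq\tau N|J|/4+j|U|$ with $j\in\{0,1\}$. By Lemma~\ref{lem:cost} and~\eqref{eq:R},
\begin{equation}\label{eq:wbound}
|w(\gamma)|\leq e^{-2AN|J|}\bigl(z^{-1}e^{jtR}\bigr)^{|U|}\prod_Ba(B).
\end{equation}
By Lemma~\ref{lem:marks} and multiplicativity,~\eqref{eq:wbound} holds with $j=1$ for all $\gamma$.

We apply Lemma~\ref{lem:KP} with $\theta=1$, taking $b$ to be $e^{AN}$ on star terms, $z_1=z_0e^{-tR}$ on sources, and $e^{tL(B)}$ on blocks. In its hypothesis, blocks contribute at most $1/3$ by~\eqref{eq:z} and sources contribute $e^2/30$. By~\eqref{eq:A}, star terms contribute at most
\[
N|W|q^Ne^{-AN}e^{2N|W|}\leq N|W|e^{-2N}\leq1/3.
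\]
For nonempty $T$, let $\kappa(T,J)$ be the sum of $w^c(n)$ over the multisets $n$ whose set of centers is $J$ and whose sources are the points of $T$, each taken once. If such an $n$ is connected and has $k$ star terms, then $L(T\cup J)\leq\sum_{B\in n}L(B)+kL(SW\cup\{\id\})$. Choose $t_1\in(0,t)$ with $t_1L(SW\cup\{\id\})\leq1$. Since $AN\geq5$, we obtain
\begin{equation}\label{eq:kTJ}
\sum_{T\ni\id}\sum_J|\kappa(T,J)|\,z_1^{|T|}e^{4|J|+t_1L(T\cup J)}\leq1.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:riesz}, parts~\eqref{it:insert} and~\eqref{it:compare}]
Let $\Pi$ be finite and sparse. By Lemmas~\ref{lem:expand} and~\ref{lem:KP}, $Z_\Pi(0)\neq0$, and we set $\mu_\Pi=Z_\Pi(0)^{-1}\prod_{g\in\Pi}F_g\cdot\mu$. Taking the coefficient of $\zeta^T$ in $\log Z_\Pi(\zeta)$ and letting $U^+$ increase to $G$, we get
\begin{equation}\label{eq:cumPi}
\kappa_{\mu_\Pi}(T)=\sum_{J\subset\Pi}\kappa(T,J).
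\end{equation}
In particular $\kappa(T,\emptyset)=\kappa(T)$. If $\Pi$ is infinite and sparse, then by~\eqref{eq:kTJ} the measures $\mu_{\Pi'}$ converge as the finite set $\Pi'$ increases to $\Pi$. Call the limit $\mu_\Pi$. It satisfies~\eqref{eq:cumPi}, and so depends measurably and equivariantly on $\Pi$.

For finite $\Pi\ni h$, the difference $\log Z_\Pi(0)-\log Z_{\Pi\setminus\{h\}}(0)$ is a sum of terms $w^c(n)$ with no source and with a star term centered at $h$. By Lemma~\ref{lem:KP}, its absolute value is at most $e^{-AN}$. This gives~\eqref{it:insert} for finite $\Pi$, and the inequality passes to the limit.

For~\eqref{it:compare}, keep only the star terms centered in $\Pi$, the sources in $U$, and the blocks. Lemma~\ref{lem:marks} now gives~\eqref{eq:wbound} with $j=0$, and so Lemma~\ref{lem:KP} applies with $z_0$ in place of $z_1$. Thus the numbers
\[
k(B)=z_0^{|B|}\bigl(|\kappa(B)|+e^{AN}|\kappa_{\mu_\Pi}(B)-\kappa(B)|\bigr)
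\]
satisfy $\sum_{B\colon v\in B\subset U}k(B)\leq1$ for every $v\in U$. Writing moments in terms of cumulants,
\[
\sum_{T\subset U}|m_{\mu_\Pi}(T)-m_\mu(T)|\leq e^{-AN}z_0^{-|U|}\prod_{\emptyset\neq B\subset U}(1+k(B))\leq e^{-AN}(e/z_0)^{|U|}.
\]
As $|U|\leq2N|W|$, this is at most $(e\beta)^{-2N}$ by~\eqref{eq:A}. The coefficients of $\Psi$ in the basis $(x_T)$ are bounded by $\|\Psi\|_\infty$, and~\eqref{it:compare} follows.
\end{proof}

\subsection{Averaging over the centers}
The removal of dense sets in~\eqref{eq:Pi} is not a local operation, and we control it by a second expansion.

\begin{proof}[Proof of Proposition~\ref{prop:riesz}, part~\eqref{it:average}]
By~\eqref{eq:cumPi},
\begin{equation}\label{eq:annealed}
m_{\mu'}(U)=\sum_{\{T_i\}}\sum_{(J_i)}\PP\Bigl(\bigcup_iJ_i\subset\Pi\Bigr)\prod_i\kappa(T_i,J_i),
\end{equation}
where $\{T_i\}$ runs over the partitions of $U$. For finite $J$, let $I_J(Y)$ be $1$ if no dense subset of $Y$ meets $J$ and $0$ otherwise. For finite $Y$, set
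\[
\Delta_J(Y)=\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}I_J(Y').
\]
Then $|\Delta_J(Y)|\leq2^{|Y|}$, and $\Delta_J(Y)=0$ unless $Y$ is a union of connected dense sets meeting $J$. By Lemma~\ref{lem:dense}, almost surely only finitely many connected dense subsets of $\Omega$ meet $J$, and $\sum_Y|\Delta_J(Y)|p^{|Y|}\leq2^{|J|}$. M\"obius inversion gives $I_J(\Omega)=\sum_{Y\subset\Omega}\Delta_J(Y)$, and so
\begin{equation}\label{eq:PJ}
\PP(J\subset\Pi)=\sum_Y\Delta_J(Y)\,\PP\bigl(Y\subset\Omega\text{ and }\Omega\cap gQ^2=\{g\}\text{ for all }g\in J\bigr).
\end{equation}

We now use new pieces: the pairs $(T,J)$ with $T\neq\emptyset$, having support $(T\cup J)\Gamma$, and the connected dense sets $Y$, having support $Y\Gamma$. Let $\gamma$ consist of pairs $(T_i,J_i)$ and sets $Y_j$, and put $J=\bigcup J_i$ and $Y=\bigcup Y_j$. If the $T_i$ are disjoint and the $Y_j$ are the components of $Y$, let $\tilde w(\gamma)$ be $\prod_i\kappa(T_i,J_i)$ times the term of~\eqref{eq:PJ} indexed by $Y$. Otherwise set $\tilde w(\gamma)=0$. Both $\Delta_J(Y)$ and the probability in~\eqref{eq:PJ} factor over parts of $\gamma$ with disjoint supports, and so $\tilde w$ is multiplicative. It is bounded by the product of the numbers $a(T,J)=|\kappa(T,J)|$ and $a(Y)=(2p)^{|Y|}$. By~\eqref{eq:annealed}, $m_{\mu'}(U)$ is the absolutely convergent sum of $\tilde w(\gamma)$ over those $\gamma$ with $\bigcup T_i=U$.

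Set $\theta=1/|\Gamma|$ and choose $t_2\in(0,t_1)$ with $t_2L(\Gamma)\leq1$. For small $z_2>0$, let
\[
b(T,J)=z_2^{|T|}e^{t_2L((T\cup J)\Gamma)},\qquad b(Y)=e^{t_2L(Y\Gamma)}.
\]
We check the hypothesis of Lemma~\ref{lem:KP}. Since $L(Y\Gamma)\leq|Y|L(\Gamma)$, a set $Y$ contributes at most $(2e^3p)^{|Y|}$. By Lemma~\ref{lem:dense}, these sets contribute at most $|\Gamma|N^{-20}\leq\theta/2$ in total. Since $L((T\cup J)\Gamma)\leq L(T\cup J)+(|T|+|J|)L(\Gamma)$, a pair $(T,J)$ contributes at most
\[
|\kappa(T,J)|\,z_2^{|T|}e^{3(|T|+|J|)+t_1L(T\cup J)}.
\]
By translation invariance, the sum over the pairs whose support contains $v$ is at most the sum over the pairs with $\id\in T$, each weighted by the size of its support. This size is at most $|\Gamma|e^{|T|+|J|}$. So by~\eqref{eq:kTJ}, the pairs contribute at most $|\Gamma|e^4z_2/z_1\leq\theta/2$ once $z_2$ is small enough.

In~\eqref{eq:log}, substitute $\zeta^T$ for the variable of $(T,J)$ and $1$ for the variable of $Y$, first for finitely many pieces, and then pass to the limit in each coefficient. This shows that $\kappa_{\mu'}(U)$ is the sum of $\tilde w^c(n)$ over the multisets $n$ whose sets $T$ partition $U$. For connected $n$ we have $L(U)\leq\sum_{P\in n}L(\supp P)$. Hence $\sum_{U\ni\id}|\kappa_{\mu'}(U)|z_2^{|U|}e^{t_2L(U)}\leq\theta$.
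\end{proof}

\section{Joinings}\label{sec:joinings}
We now choose a balanced function supported on a small random code and verify~\eqref{eq:goal}. A given point is a center with probability about $p$, and so the events we discard must have probability $o(p)$.

\subsection{Choosing the code}
Let $M=\lceil e^{\varepsilon^2N/4}\rceil$ and consider words $c_1,\dots,c_M\in\Sigma^S$. Given a test, say that the index $j$ \emph{fits} $\by$ if
\[
\Bigl|\sum_{s\in S}f(c_j(s))\,\xi_s(\by)\Bigr|>\varepsilon N.
\]
Let $\CB_0$ be the set of $\by$ that some index fits. For $1\leq i\leq r$ and $h\in Q$, let $\CB_{i,h}$ be the set of $\by$ for which some $j$ with $c_j\neq(y^i[hs])_{s\in S}$ fits $\by$, or for which
\begin{equation}\label{eq:self}
\Bigl|\sum_{s\in S\colon s^{-1}hs\notin D}f(y^i[hs])\,\xi_s(\by)\Bigr|>(\varepsilon+\sigma)N.
\end{equation}

\begin{lem}\label{lem:code}
There are words $c_1,\dots,c_M$ and a balanced function $F$ supported on them such that for every test,
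\[
\mu^{\otimes r}(\CB_0)+p\sum_{i=1}^r\sum_{h\in Q}\int_{\CB_{i,h}}F_h(y^i)\,d\mu^{\otimes r}(\by)\leq pN^{-1/2}.
\]
\end{lem}
\begin{proof}
Choose the words independently with law $\nu^S$, and let
\[
F^0(c)=\frac1M\sum_{l=1}^M\frac{\one\{c=c_l\}}{\nu^S(c)}.
\]
Then $\EE F^0(c)=1$ for all $c\in\Sigma^S$. We first correct $F^0$ to a balanced function. The number $d$ of indices with $|\alpha|\leq\tau N$ is at most $(eq/\tau)^{\tau N}$, and so $d\beta^{\tau N}\leq M^{1/20}$ by~\eqref{eq:tau}. Let $\mathcal G$ be the $d\times d$ matrix with entries $\int u_\alpha u_{\alpha'}F^0\,d\nu^S$. Its mean is the identity, and each entry has variance at most $\beta^{2\tau N}/M$. So with probability tending to $1$, it is within $M^{-1/3}$ of the identity in Hilbert--Schmidt norm. In this case set $\omega=\sum_{|\alpha|\leq\tau N}(\mathcal G^{-1})_{\alpha,0}u_\alpha$. Then $|\omega-1|\leq2M^{-1/3}d\beta^{\tau N}\leq1$. Thus $F=\omega F^0$ is balanced and $F\leq2F^0$.

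For fixed $\by$, Hoeffding's inequality shows that a given index fits $\by$ with probability at most $2e^{-\varepsilon^2N/2}$. Hence $\EE\mu^{\otimes r}(\CB_0)=O(e^{-\varepsilon^2N/4})$. Where the $l$th term of $F^0_h(y^i)$ is nonzero, the first condition defining $\CB_{i,h}$ implies that some $j\neq l$ fits $\by$. This event is independent of $c_l$. So the expected integral of $F^0_h(y^i)$ over this part of $\CB_{i,h}$ is also $O(e^{-\varepsilon^2N/4})$.

The set defined by~\eqref{eq:self} does not depend on the words, and so the expected integral over it is its $\mu^{\otimes r}$-measure. Condition on all coordinates of $\by$ other than $y^i$. The term indexed by $s$ then has mean $\pm\Cov_\mu(x_{kT_0},x_{T_i})$ with $k=s^{-1}hs\notin D$, which is at most $\sigma$ in absolute value. This term is a bounded combination of two monomials in the coordinates $\{s,hs\}W$. So by Lemma~\ref{lem:cov}, the sum has variance $O(N)$, uniformly in $h$. By Chebyshev's inequality, the set has measure $O(1/N)$.

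With $2F^0$ in place of $F$, the expression in the statement therefore has expectation $O(pN^{2\eta-1})=o(pN^{-1/2})$. There are finitely many tests, and Markov's inequality completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step} in the non-amenable case}
Take $F$ from Lemma~\ref{lem:code} and let $\mu'=\EE\mu_\Pi$. By Proposition~\ref{prop:riesz}, $\mu'$ is clustering, and $\|\mu'-\mu\|_\ell\leq\varepsilon$ when $N$ is large. It remains to prove~\eqref{eq:goal}.

Fix a test and an $H$-invariant coupling $\lambda$ of $\mu'$ with $(\mu')^{\otimes r}$. Choosing $\Pi$ and then $x$ with law $\mu_\Pi$ gives a $G$-invariant law for the pair $(x,\Pi)$. Given $(x,\by)$ with law $\lambda$, choose $\Pi,\Pi^1,\dots,\Pi^r$ independently according to the conditional laws of the set of centers given $x,y^1,\dots,y^r$, respectively. The resulting joint law is $H$-invariant, and the pairs $(y^i,\Pi^i)$ are independent.

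Call an outcome \emph{bad} if one of the following holds:
\begin{enumerate}
\item some $(\Pi^i\setminus Q)\cup\{\id\}$ is not sparse, or two of the $\Pi^i$ meet $Q$;
\item no $\Pi^i$ meets $Q$, and $\by\in\CB_0$;
\item exactly one $\Pi^i$ meets $Q$, say in the point $h$, and $\by\in\CB_{i,h}$.
\end{enumerate}
By Lemma~\ref{lem:Pi}, the first event has probability at most $rN^{-19}+r^2p^2|Q|^2=o(p)$. Off this event, condition on $\Pi^1,\dots,\Pi^r$. If $\Pi^i$ misses $Q$, apply Proposition~\ref{prop:riesz}\eqref{it:compare} to it with $V=\{\id\}$. If $\Pi^i\cap Q=\{h\}$, apply Proposition~\ref{prop:riesz}\eqref{it:insert}, and then apply~\eqref{it:compare} to $\Pi^i\setminus\{h\}$ with $V=\{\id,h\}$. Since $F\leq\beta^{2N}$ and $\PP(h\in\Pi^i)\leq p$, the remaining bad outcomes have probability at most
\[
\mu^{\otimes r}(\CB_0)+re^{-2N}+2p\sum_{i=1}^r\sum_{h\in Q}\Bigl(\int_{\CB_{i,h}}F_h(y^i)\,d\mu^{\otimes r}+re^{-2N}\Bigr)=o(p).
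\]

Assume that $\id\in\Pi$ and the outcome is not bad. We claim that
\begin{equation}\label{eq:onstar}
\Bigl|\sum_{s\in S}\varphi_s\Bigr|\leq(\varepsilon+\sigma)N+2\sum_{s\in S}\chi_s.
\end{equation}
By Proposition~\ref{prop:riesz}\eqref{it:insert}, almost surely $(x[s])_{s\in S}=c_j$ for some $j$. If $j$ does not fit $\by$, the claim is clear. If it does, then some $\Pi^i$ meets $Q$ in a point $h$ and $\by\notin\CB_{i,h}$. Thus $y^i[hs]=x[s]$ for all $s\in S$. As~\eqref{eq:self} fails, the terms with $s^{-1}hs\notin D$ sum to at most $(\varepsilon+\sigma)N$ in absolute value. For each other $s$, the element $k=s^{-1}hs\in D$ satisfies $y^i[sk]=x[s]$, and so $\chi_s=1$. This proves the claim.

Since $S\subset H$, invariance gives
\[
\EE\Bigl[\one\{\id\in\Pi\}\sum_{s\in S}\varphi_s\Bigr]=\EE\bigl[|\Pi\cap S^{-1}|\,\varphi\bigr],
\]
and the same holds for $\chi$. Integrate~\eqref{eq:onstar} over $\{\id\in\Pi\}$, using the bound $2N$ on the bad outcomes, and divide by $pN$. By Lemma~\ref{lem:Pi}\eqref{it:cover},
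\[
\Bigl|\int\varphi\,d\lambda\Bigr|\leq\varepsilon+\sigma+2\int\chi\,d\lambda+o(1),
\]
uniformly in $\lambda$. This gives~\eqref{eq:goal} for large $N$.\qed

\section{Amenable groups}\label{sec:amenable}
We prove the second case of Proposition~\ref{prop:step}. Here the stars are translates of a F\o lner set, and we can simply write words on them, letting one star overwrite another. The parameters of Sections~\ref{sec:stars}--\ref{sec:joinings} are no longer in use.

\subsection{The perturbation}
Let $K\supset W^2$ witness that $\mu$ is finitely dependent, and fix $E>0$ with $(3\ell^2+4r+6)e^{-E}\leq\varepsilon$. Let $S$ run through finite sets with $N=|S|\to\infty$ and $|Sk\triangle S|=o(N)$ for each $k\in G$. Set $p=E/N$ and $M=\lceil e^{\sqrt N}\rceil$.

A \emph{layout} consists of a set $\Omega$ of centers, containing each point of $G$ independently with probability $p$, together with an independent uniform priority in $[0,1]$ and label in $\{1,\dots,M\}$ for each center. The \emph{cell} $V_g$ of $g\in\Omega$ is the part of $gS$ not covered by stars of higher priority. A point $v$ lies in no cell with probability at most $e^{-E}$, and
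\begin{equation}\label{eq:boundary}
\PP(v\text{ lies in a cell not containing }vk)\leq p|S\triangle Sk^{-1}|=o(1).
\end{equation}
Call $v$ \emph{interior} if $vK$ lies in one cell. This fails with probability at most $e^{-E}+o(1)$.

Given $c_1,\dots,c_M\in X$, set $x_v=(c_j)_{g^{-1}v}$ if $v\in V_g$ and $g$ has label $j$, and set $x_v=1$ outside the cells. The law $\mu'$ of $x$ is invariant and finitely dependent, as witnessed by $S^{-1}S$. We choose the $c_j$ independently with law $\mu$, and show that $\mu'$ is as required with probability tending to $1$.

Let $|T|\leq\ell$. If all points of $T$ are interior and the cells meeting $T$ have distinct labels, then the mean of $x_T$ over the words is $m_\mu(T)$. So $|\EE m_{\mu'}(T)-m_\mu(T)|\leq2\ell e^{-E}+o(1)$, uniformly in $T$. Changing one word changes $m_{\mu'}(T)$ by at most $2\ell/M$, and so its variance is $O(1/M)$ by the Efron--Stein inequality. Up to translation, only polynomially many such $T$ are connected in the graph defined by $S^{-1}S$. Thus with probability tending to $1$, all of these satisfy $|m_{\mu'}(T)-m_\mu(T)|\leq3\ell e^{-E}$. For large $N$ we have $K\subset S^{-1}S$, and then both moments factor over components. Hence $\|\mu'-\mu\|_\ell\leq3\ell^2e^{-E}\leq\varepsilon$.

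\subsection{Its joinings}
Fix a test, and let $y^1,\dots,y^r$ come from independent layouts. Call this family of layouts \emph{regular} if all of its centers whose stars meet $S$ have distinct labels. This fails with probability at most $r^2N^4/M$. Say that $s\in S$ is \emph{$j$-ordinary} if it is interior in all $r$ layouts and lies in no cell with label $j$ whose center $h$ satisfies $s^{-1}hs\in D$. Set
\[
\psi_{j,s}=f(c_j[s])\,\xi_s(\by)\,\one\{s\text{ is $j$-ordinary}\}.
\]

Fix $j$ and a regular family of layouts, and regard $\psi_{j,s}$ as a function of the words. Its mean is zero unless $s$ is $j$-ordinary and lies in a cell with label $j$, say in the $i$th layout and with center $h$. In that case the mean is at most $|\Cov_\mu(x_{kT_0},x_{T_i})|\leq\sigma$ in absolute value, where $k=s^{-1}hs$. Each $\psi_{j,s}$ uses boundedly many coordinates of the words, and by regularity each coordinate is used by boundedly many $s$. As $\mu$ is finitely dependent, $S$ splits into boundedly many classes within which these variables are independent. Applying Hoeffding's inequality in each class, we find $a>0$, not depending on $N$, such that for every $V'\subset S$,
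\begin{equation}\label{eq:hoeff}
\Bigl|\sum_{s\in V'}\psi_{j,s}\Bigr|\leq\sigma|V'|+\varepsilon N/E
\end{equation}
with probability $1-O(e^{-aN})$.

We only need this for a small family of sets $V'$. Fix a finite set $B\subset G$ with $2^{2/|B|}\leq e^{a/2}$. Let $S'\subset S$ be maximal with the sets $sB$, $s\in S'$, disjoint. Then $|S'|\leq2N/|B|$, and there is a map $\pi\colon S\to S'$ with $\pi(s)\in sBB^{-1}$. The family $\CV$ of preimages under $\pi$ has at most $e^{aN/2}$ members. For any $V\subset S$, the set $V'=\pi^{-1}(V\cap S')\in\CV$ satisfies
\begin{equation}\label{eq:approx}
|V\triangle V'|\leq2\sum_{k\in BB^{-1}}|Vk\setminus V|.
\end{equation}
Call the family of layouts \emph{bad} if it is not regular, or if~\eqref{eq:hoeff} fails for some $j$ and some $V'\in\CV$. Averaged over the words, this has probability $O(N^4/M+Me^{-aN/2})$. So we can fix words for which $\|\mu'-\mu\|_\ell\leq\varepsilon$ and, for every test, bad families have probability $o(p)$.

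\begin{proof}[Proof of Proposition~\ref{prop:step} in the amenable case]
Let $\lambda$ be an invariant coupling of $\mu'$ with $(\mu')^{\otimes r}$. As in Section~\ref{sec:joinings}, extend it to an invariant law that includes the $r+1$ layouts, with those of $y^1,\dots,y^r$ independent. Let $n_s$ indicate that $s$ fails to be interior in one of the $r+1$ layouts.

Assume that $\id$ is a center in the layout of $x$, with label $j$ and cell $V$. Let $s\in V$ have $n_s=0$. If $s$ is $j$-ordinary, then $\varphi_s=\psi_{j,s}$. If not, then for some $i$ and $h$ the element $k=s^{-1}hs\in D$ satisfies $y^i[sk]=c_j[s]=x[s]$, and so $\chi_s=1$. Thus, unless the layouts are bad,
\[
\Bigl|\sum_{s\in V}\varphi_s\Bigr|\leq\sigma|V|+\varepsilon N/E+3|V\triangle V'|+\sum_{s\in V}(2\chi_s+4n_s).
\]
Integrate this over the event that $\id$ is a center. By invariance, the integral of $\sum_{s\in V}\varphi_s$ equals the integral of $\varphi$ over the event that $\id$ lies in a cell. The same holds with $\chi_s$, $n_s$, or $1$ in place of $\varphi_s$. In the same way,~\eqref{eq:boundary} and~\eqref{eq:approx} show that the integral of $|V\triangle V'|$ is $o(1)$. The bad layouts contribute at most $2N\cdot o(p)=o(1)$. Hence
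\[
\Bigl|\int\varphi\,d\lambda\Bigr|\leq\varepsilon+\sigma+2\int\chi\,d\lambda+(4r+6)e^{-E}+o(1),
\]
uniformly in $\lambda$, and~\eqref{eq:goal} follows.
\end{proof}

\section{Factors, centralizers, and Bernoulli shifts}\label{sec:consequences}
\subsection{Factors}
As in Chaika and Kra~\cite{CK}, we express the Markov operator of a factor through the elements of the group and use that it is idempotent. With minimal self-joinings this is the classical argument of~\cite{rudolph,dJR}.

\begin{proof}[Proof of Corollary~\ref{cor:prime}]
If $G_0$ is a non-trivial finite normal subgroup, then in any free action the $G_0$-invariant sets form a proper non-trivial factor. For the converse, take the action of Theorem~\ref{thm:main} and let $P$ be the conditional expectation onto a factor. Applying Lemma~\ref{lem:list} to the ergodic components of the relatively independent joining over this factor, we obtain
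\[
Pu(x)=a\int u\,d\mu+\sum_{g\in G}\pi(g)u(gx),
\]
where $\pi$ is a conjugation invariant measure of mass $1-a$. The graphs of the elements of $G$ are essentially disjoint and are null for $\mu\otimes\mu$, and so $P$ determines $\pi$. Thus $P=P^*=P^2$ implies that $\pi$ is symmetric and $\pi*\pi=\pi$. If $\pi=0$, the factor is trivial. Otherwise $\pi$ is a probability measure whose support is a normal subgroup $G_0$. The finite set on which $\pi$ is maximal is invariant under multiplication by $G_0$, and so $G_0$ is finite. By hypothesis it is trivial, and $P$ is the identity.
\end{proof}

\subsection{Centralizers}
\begin{proof}[Proof of Corollary~\ref{cor:cent}]
In a free action, the center of $G$ embeds in the center of the centralizer. Conversely, let $\iota$ embed the center of $G$ in the center of $\Lambda$. Let $\tilde G$ be the quotient of $G\times\Lambda$ by the central subgroup of pairs $(g,\iota(g)^{-1})$. Both $G$ and $\Lambda$ embed in $\tilde G$, and the elements of $\tilde G$ commuting with $G$ are exactly those of $\Lambda$.

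Apply Theorem~\ref{thm:main} to $\tilde G$ and restrict the action to $G$. If $\Phi$ commutes with $G$, its graph carries an ergodic $G$-invariant joining that is not the product. Hence $\Phi(x)=g(x)x$ almost everywhere, with $g(x)\in\tilde G$. By freeness, $g(hx)=hg(x)h^{-1}$ for $h\in G$. So a level set of $g(\cdot)$ of positive measure is invariant under a finite index subgroup of $G$, and by mixing it has full measure. Thus $\Phi$ is given by a single element of $\tilde G$ commuting with $G$, meaning an element of $\Lambda$.
\end{proof}

\subsection{Limits of factors of Bernoulli shifts}
We end by justifying the claim made in the introduction. The interpolation in the proof is the one used by Gamarnik and Sudan~\cite{GS} for local algorithms.

\begin{prop}\label{prop:bernoulli}
Let $G$ be non-amenable, and let $\mu$ be a weak* limit of the laws of equivariant measurable maps $\Phi_n$ from the Bernoulli shift $[0,1]^G$ to $X$. If $\mu$ is not a point mass, then it has uncountably many ergodic $2$-fold self-joinings.
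\end{prop}
\begin{proof}
For $s\in[0,1]$, obtain $\omega'$ from $\omega\in[0,1]^G$ by resampling each coordinate independently with probability $s$. Let $\lambda_{n,s}$ be the law of $(\Phi_n\omega,\Phi_n\omega')$. It is a factor of a Bernoulli shift, and so the representation on its mean zero functions is contained in a multiple of the regular representation. With $\pi$ and $\rho<1$ as in the proof of Lemma~\ref{lem:star}, every continuous $u$ on $X^2$ therefore satisfies
\[
\Bigl\|\sum_g\pi(g)\,u\circ g-\int u\Bigr\|_2\leq\rho\Bigl\|u-\int u\Bigr\|_2
\]
with respect to $\lambda_{n,s}$. This inequality passes to weak* limits and implies ergodicity. The function $s\mapsto\int x_\id y_\id\,d\lambda_{n,s}$ is continuous, equals $1$ at $s=0$, and its value at $s=1$ tends to $m_\mu(\{\id\})^2<1$. Choosing $s=s_n$ appropriately and passing to a subsequence, we obtain ergodic self-joinings of $\mu$ for which $\int x_\id y_\id$ takes any value in $(m_\mu(\{\id\})^2,1)$.
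\end{proof}

By Lemma~\ref{lem:list}, the action of Theorem~\ref{thm:main} has only countably many ergodic self-joinings. So for non-amenable $G$, it is not weakly contained in a Bernoulli shift.

\end{document}
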